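# Infinitely many layering transitions and the wetting exponent of the three-dimensional Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that, at low temperature, the wetting transition of the three-dimensional Ising model is the accumulation point of an infinite sequence of first-order layering transitions. We locate these transitions and compute the wetting exponent. It depends on the temperature and is smaller than the Solid-On-Solid value 3. We also find the asymptotic height of the interface above a hard floor, which is strictly below the value conjectured by Chen, Gheissari and Lubetzky. The main tool is an exact, signed version of the Gheissari–Lubetzky decomposition of pillars into increments.

## 1. Model and results

Consider spins $\sigma_z=\pm1$ on $\mathbb Z^2\times\{1,2,\dots\}$, with Hamiltonian
$$J\sum_{z\sim z'}(1-\sigma_z\sigma_{z'})+K\sum_{z\text{ in layer }1}(1+\sigma_z).$$
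The wall prefers minus, and there is no bulk field. As in [ADM1], put
$$t=e^{-4\beta J},\qquad u=2\beta(J-K).$$
Set the spins in layers $\le0$ to minus. A *face* is a unit square separating unequal neighbours. A configuration then has weight $t^{\#\text{faces}/2}e^{uN_1}$, where $N_1$ is the number of pluses in layer 1. The case $u=0$ is the *hard floor*.

Let $\eta^h$ be minus in layers $\le h$ and plus above. Call two faces adjacent if they share a point. If $\sigma=\eta^h$ outside a finite set, its faces have one infinite component, the *interface*. The other components are *bubbles*. We identify the interface with the configuration $I$ that has exactly these faces. A column is *flat at level $j$* if $I=\eta^j$ on it.

For finite $\Lambda\subset\mathbb Z^2$, let $Z^h_{\Lambda,N}$ and $Z^-_{\Lambda,N}$ be the partition functions in $\Lambda\times\{1,\dots,N\}$ with boundary conditions $\eta^h$ and minus. Let $P^h_\Lambda$ and $P^-_\Lambda$ be the limits of the corresponding measures as $N\to\infty$. Put
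$$Z_h(\Lambda)=\lim_{N\to\infty}t^{-|\Lambda|/2}Z^h_{\Lambda,N}/Z^-_{\Lambda,N}.$$
Let $Z_*(\Lambda)$ be the same limit without a wall, in $\Lambda\times\{-N,\dots,N\}$. With $\Lambda_n$ the $n\times n$ square, the wetting free energy is
$$F(u)=\lim_{n\to\infty}n^{-2}\log\big(Z_0(\Lambda_n)/Z_*(\Lambda_n)\big).$$
Wetting is *complete* if $F=0$ and *partial* if $F>0$. Write $P^+$ and $P^-$ for the maximal and minimal Gibbs states of the half-space.

### Previous results

Fröhlich and Pfister [FP] proved that there is a threshold $u_w$ between complete and partial wetting. Their bounds give $0\le u_w\le 2t^2+O(t^3)$.

It is conjectured that, as $u\downarrow u_w$, the minus film thickens through infinitely many first-order transitions; see [PSW], [IV, §2.1.3] and [L1, §1.1]. Basuev [Ba] treated layering driven by a bulk field, and gave low-order equations for the first three zero-field lines. Alexander, Dunlop and Miracle-Solé [ADM1] computed formal series for the first eight lines. They observed cancellations for which they had no systematic explanation. They also noted that even a temperature-driven wetting transition, which requires $u_w>0$, was unproved.

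For the Solid-On-Solid (SOS) approximation, which has no bubbles or overhangs, Lacoin [L1, L2] proved the conjecture after partial results in [ADM2]. There $F\asymp(u-u_w)^3$.

For the Ising model with a hard floor, Chen, Gheissari and Lubetzky [CGL] showed that the typical height in a box of side $n$ lies between $(1-C/\beta)\xi^{-1}\log n$ and $\xi^{-1}\log n$. Here $\xi$ is the decay rate, in the plus phase, of a point-to-plane connection outside the infinite plus cluster. They conjectured that the upper bound is sharp.

### New results

Put $\delta=t^{1/300}$. The constants $C$ and $O(\cdot)$ are absolute, while $C_t$ and $\asymp$ may depend on the fixed parameters.

**Theorem 1.** There are $t_0>0$ and functions, analytic near $t=0$,
$$u_w=t^2-t^3+O(t^4),\qquad \lambda=t^2(1-t+O(t^2)),\qquad \mu=t^3(1-2t+O(t^2)),$$
such that the following holds for $0<t<t_0$ and $|u|<t$.

(a) For $u\le u_w$, $F(u)=0$ and $P^+=P^-$. For $u>u_w$, $F(u)>0$.

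(b) There is a sequence $t=u_{-1}>u_0>u_1>\cdots$ with
$$u_h-u_w=2t^3(\mu/\lambda)^h(1+O(t))\qquad\text{for all }h\ge0.$$
On $(u_h,u_{h-1})$, $F$ is $C^\infty$ and $F'=\lambda^h(1+O(t))$. In particular, $F'$ jumps at every $u_h$ with $h\geq 0$.

(c) For $u\in(u_h,u_{h-1})$ the film has thickness $h$, in the sense that $P^+(\sigma_z\ne\eta^h_z)\le\delta$ for every $z$. At $u=u_h$ there are two horizontally translation-invariant Gibbs states, of thicknesses $h$ and $h+1$.

(d) As $u\downarrow u_w$, $F(u)\asymp(u-u_w)^\nu$, where
$$\nu=\frac{\log\mu}{\log(\mu/\lambda)}=3-\frac{t+O(t^2)}{\log(1/t)}.$$

The thickness does not change outside this window. Wetting is complete for $u\le0$ by [FP], and the thickness is $0$ for $u\ge t$ by monotonicity.

The gaps in (b) agree with the formal series of [ADM1] for $h=0$ and $2\le h\le6$. For $h=1$ their printed series gives $t^4$, where we obtain $2t^4$.

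**Theorem 2.** Fix $0<t<t_0$ and $-t<u\le u_w$. Put
$$h_n=\frac{\log n}{\log(1/\lambda)}\ \text{ if }u<u_w,\qquad h_n=\frac{\log n}{\log(1/\mu)}\ \text{ if }u=u_w.$$
With $P^0_{\Lambda_n}$-probability tending to 1, all but $\delta n^2$ columns are flat at a level in $[h_n-C_t\log\log n,\ h_n+C_t]$. The bound on the number of columns flat above $h_n+C_t$ also holds in the cube of side $n$ with a plus top.

Theorem 2 disproves the conjecture of [CGL] for the Ising model. Indeed, a spin with a minus neighbour is minus with conditional probability at least $t^2/(1+t^2)$. Forcing a column of minuses gives $e^{-\xi}\ge t^2/(1+t^2)>\lambda$. So at $u=0$ the ratio $h_n/(\xi^{-1}\log n)$ is a constant less than 1.

### Method

An interface at level $h$ feels the wall through long thin excitations. Gheissari and Lubetzky [GL] cut a tall pillar at the layers where its cross-section is one site. This splits it into a base and a sequence of increments.

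We apply that decomposition to the signed terms of the free energy, and we also cut at dominoes. The resulting increments factorize exactly. This gives a free energy $a\lambda^h-b\mu^h$ for level $h$, up to smaller terms, and explains the cancellations in [ADM1]. The wetting point is the zero of $a$.

The competition between site and domino spikes is known from the SOS model [ADM2, L1]. Attaching a variable to each layer is a device from particle-structure analysis [Sc, BF]. Section 2 follows [D, HKZ], and Section 6 follows [Z, BI].

## 2. Contours

Distance and connectedness in $\mathbb Z^2$ refer to the $\ell^\infty$ norm unless stated otherwise. Let $V^+$ be the 1-neighbourhood of $V$, and put $\partial V=V^+\setminus V$ and $V^-=\{x:\{x\}^+\subset V\}$. Call $V$ *full* if it is finite and $V^c$ is connected.

For a function $G$ of rectangles, define
$$\Delta_LG=G(L\times L)-G(L\times(L-1))-G((L-1)\times L)+G((L-1)\times(L-1)).$$
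Suppose $G$ is a translation-invariant sum over objects contained in the rectangle. Then $\Delta_LG$ counts exactly once each translation class that fits in an $L\times L$ square.

We use the following form of the cluster expansion [KP; FV, Ch. 5]. Let polymers have connected supports $S\subset\mathbb Z^2$, and be compatible when their supports are at distance at least 2. Suppose the weights are translation invariant, and that the polymers with support $S$ have total absolute weight at most $(C\varepsilon)^{|S|}$, with $\varepsilon$ small. Then the expansion converges for every subfamily of polymers. The clusters of total size at least $k$ in which some polymer surrounds, or comes within distance 1 of, a given site have total absolute weight at most $(C'\varepsilon)^k$. In particular, the free energy $f$ satisfies
$$|f|\le C\varepsilon,\qquad \big|\log Z(V)-f|V|\big|\le C\varepsilon|\partial V|,\qquad|\Delta_L\log Z-f|\le(C\varepsilon)^L.\tag{1}$$

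In this section $t,u$ are complex with $|t|,|u|\le r$, where $r$ is small. We put $\varepsilon=r^{1/200}$.

### Summing out the bubbles

For an interface $I$, let $m_x$ be the number of horizontal faces in column $x$, minus 1, plus half the number of vertical faces on its sides. The excess area $m=\sum_x m_x$ is even.

Call $x$ *regular* if the nine columns of $\{x\}^+$ are flat at one level. Let $\mathrm{Irr}(I)$ be the set of other columns. Each of these lies within distance 1 of a column with $m_y\ge\frac12$, so $|\mathrm{Irr}(I)|\le18m$.

The bubbles form a hard-core gas. Its cluster weights $\Phi(\mathcal C)$ satisfy, by [KP],
$$\sum_{\mathcal C\text{ touching a given face}}|\Phi(\mathcal C)|\,r^{-3|\mathcal C|/8}\le1,\tag{2}$$
where $|\mathcal C|$ counts faces. Let $X(\mathcal C)$ be the 1-neighbourhood of the projection of the sites enclosed by the bubbles of $\mathcal C$. It is connected, and $|X(\mathcal C)|\le5|\mathcal C|$.

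For connected $X$, define
$$\varphi_X(I)=u\,\mathbf 1\{X=\{x\}^+\text{ for some }x\text{ with }I_{(x,1)}=+\}-\sum_{\substack{X(\mathcal C)=X\\ \mathcal C\text{ touches }I}}\Phi(\mathcal C).$$
This depends only on the columns of $I$ in $X$. By (2),
$$|\varphi_X|\le2r^{|X|/20}n_X,\qquad n_X=\sum_{x\in X}(1+m_x).\tag{3}$$

For full $V$, write $\mathcal Z_h(V)=Z_h(V^-)$. Thus $Z_h(\Lambda)=\mathcal Z_h(\Lambda^+)$ for a rectangle $\Lambda$. Dividing the partition function of the bubbles that avoid $I$ by that of all bubbles gives
$$\mathcal Z_h(V)=\sum_{I}t^{m/2}\prod_{X\subset V}e^{\varphi_X(I)}.\tag{4}$$
The sum is over interfaces at level $h$ at infinity with $\mathrm{Irr}(I)\subset V$. For physical parameters, its terms are positive and proportional to the law of the interface.

### Contour weights

A *contour* is a pair $\Gamma=(S,I)$, where $S$ is finite, nonempty and connected, and $I$ is an interface with $\mathrm{Irr}(I)\subset S$. Each component $A$ of $S^c$ is flat at one level $h(A)$. The level of the infinite component is the *exterior level*. The finite components are the *interiors*, and their union with $S$ is the *hull*. Put
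$$\rho(\Gamma)=t^{m/2}\sum_{\mathcal X:\ \mathrm{Irr}(I)\cup\bigcup\mathcal X=S}\ \prod_{X\in\mathcal X}(e^{\varphi_X(I)}-1).$$

In (4), write $e^\varphi=1+(e^\varphi-1)$, expand, and split $\mathrm{Irr}(I)\cup\bigcup\mathcal X$ into components $S$. The inner and outer boundaries of each component of $S^c$ are connected [FV, Ch. 7]. Hence each such boundary has a single level. Hence also $I$ is connected exactly when its faces over each $S$ are connected.

It follows that $\mathcal Z_h(V)$ is the sum of $\prod\rho(\Gamma)$ over compatible families of contours in $V$ with matching levels. Summing first over everything inside the outermost contours gives
$$\mathcal Z_h(V)=\sum_{\text{outermost families}}\ \prod_\Gamma\Big(\rho(\Gamma)\prod_{A\text{ interior of }\Gamma}\mathcal Z_{h(A)}(A^-)\Big).\tag{5}$$

**Lemma 3.** Put $\bar\rho(\Gamma)=r^{m/2}r^{|S\setminus\mathrm{Irr}(I)|/40}e^{|S|+m}$. Then $|\rho|\le\bar\rho$, even if the constant 2 in (3) is replaced by 3. For a given support $S$ and exterior level,
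$$\sum_\Gamma\bar\rho(\Gamma)\,r^{-m/4}\le\varepsilon^{|S|}.\tag{6}$$

*Proof.* Use $|e^\varphi-1|\le\theta(e^{|\varphi|/\theta}-1)$ with $\theta=r^{|X|/40}$. The sets in $\mathcal X$ cover $S\setminus\mathrm{Irr}(I)$, and $\sum_{X\subset S}3r^{|X|/40}n_X\le|S|+m$. This proves the first claim.

The faces over $S$ form a connected set of size $|S|+m$ containing a prescribed face. So there are at most $C^{|S|+m}$ contours with given $m$. Since $r^{m/4}\le r^{m/8}r^{|\mathrm{Irr}(I)|/144}$, the sum in (6) is at most $(Cr^{1/144})^{|S|}$. ∎

These bounds are uniform in the height $N$ of the box. So the limit defining $Z_h(\Lambda)$ is uniform and analytic on the polydisc.

Without the wall, the weights depend only on the *shape* $\gamma$ of a contour, meaning the contour modulo vertical translation. Call them $\rho_*(\gamma)$. A compatible family of shapes has a unique matching placement. Thus $Z_*(\Lambda)$ is a polymer partition function in $\Lambda^+$. Let $f_*$ be its free energy.

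## 3. Boxes of side proportional to the height

Put $\ell_h=2000(h+1)$.

**Lemma 4.** There is $r_0>0$ such that $|Z_h(\Lambda)/Z_*(\Lambda)-1|\le\frac12$ for all $h\ge0$, all rectangles $\Lambda$ with sides at most $\ell_h$, and all complex $|t|,|u|\le r_0$.

*Proof.* Take $r=r_0$ and $V=\Lambda^+$. For $j\ge0$, let $\rho_j(\gamma)$ be the weight of the shape $\gamma$ placed at exterior level $j$. Set it to $0$ if that contour crosses the wall. For $j<0$, put $\rho_j=\rho_*$. Then $Z_h(\Lambda)$ is the sum of $\prod\rho_{j(\gamma)}(\gamma)$ over all compatible families of shapes in $V$. The level $j(\gamma)$ is determined by the shapes that surround $\gamma$.

We claim that, for $j\ge0$,
$$|\rho_j-\rho_*|\le2\bar\rho\,r^{j/4-m/8}.\tag{7}$$
This is immediate if $j\le m/2$, so let $j>m/2$. A layer containing a vertical face contains at least four, so the contour stays more than $j/2$ above the wall. The potentials $\varphi_X$ and $\varphi^*_X$, with and without the wall, then differ only through clusters with $|\mathcal C|\ge2j$. By (2),
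$$|\varphi_X-\varphi_X^*|\le2r^{j/4}r^{|X|/20}n_X,\qquad|\varphi^*_X|\le r^{|X|/20}n_X.$$
So Lemma 3 applies to $\varphi^*+z(\varphi-\varphi^*)$ for $|z|\le r^{-j/4}$. The Schwarz lemma in $z$ gives (7).

Now expand $\rho_j=\rho_*+(\rho_j-\rho_*)$. Call the shapes that receive the second term *sources*. The terms with no source sum to $Z_*(\Lambda)$.

In the other terms, *mark* the sources and all shapes that surround a source. The marked shapes determine their own levels. The unmarked shapes form a polymer gas from which some polymers have been removed. Its partition function, divided by $Z_*(\Lambda)$, has modulus at most $\exp\sum_{\text{marked}}|S|$.

Suppose there are $k$ sources, at levels $j_1,\dots,j_k\ge0$. Root each at the lexicographically first site of its support. That column is flat at the exterior level of the source.

For $1\le i\le h$, let $k_i$ be the number of sources of level less than $i$. In the interface built from the marked shapes, layer $i$ contains at least $k_i$ pluses. It therefore contains at least $4\sqrt{k_i}$ vertical faces. Hence
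$$\frac18\sum_{\text{marked}}m+\frac14\sum_sj_s\ \ge\ \frac14\sum_{i=1}^h\big(\sqrt{k_i}+k-k_i\big)\ \ge\ \frac{h\sqrt k}4.$$

After we extract the factor $r^{h\sqrt k/4}$, each marked shape has weight at most $2\bar\rho\,r^{-m/4}e^{|S|}$. Its hull contains a root. By (6), the sum over marked families with given roots is at most $(C\varepsilon)^k$. Thus
$$|Z_h(\Lambda)/Z_*(\Lambda)-1|\le\sum_{k\ge1}\frac{|V|^k}{k!}(C\varepsilon)^kr^{h\sqrt k/4}.$$
For $h=0$ this is small, because $|V|$ is bounded. For $h\ge1$, use $|V|^k/k!\le e^{2\sqrt{k|V|}}\le e^{Ch\sqrt k}$ and take $r_0$ small. ∎

Write $\mathcal W_h(\Lambda)=\log(Z_h(\Lambda)/Z_*(\Lambda))$. For $L\le\ell_h$, the function $\Delta_L\mathcal W_h$ is analytic and bounded by 4 on the polydisc of radius $r_0$. Our approximation to the free energy of level $h$ is
$$g_h=\Delta_{\ell_h}\mathcal W_h.$$

## 4. The increment decomposition

In this section we work in the ring $\mathcal R=\mathbb R[[t,u]]$ of formal power series.

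At finite height, each of the four partition functions in $Z_h/Z_*$ is a polymer partition function, up to its ground-state weight. Here a polymer is a nearest-neighbour component of the set of columns where $\sigma$ differs from the boundary condition, together with its spins. Every boundary edge of such a component carries a vertical face. So a cluster of these *column polymers* with an $i\times j$ bounding rectangle has weight divisible by $t^{i+j}$.

The formal cluster expansion therefore shows that $W_h=\lim n^{-2}\mathcal W_h(\Lambda_n)$ exists coefficientwise, and that
$$\Delta_L\mathcal W_h\equiv W_h\pmod{t^L}.\tag{8}$$

Put $w=u-t^2+t^3$, and define the ideals
$$\mathfrak a=(w,t^3),\qquad \mathfrak b=(t,u)\,\mathfrak a=(w^2,tw,t^4).$$

**Proposition 5.** There are $\lambda,\mu\in\mathbb R[[t]]$, with the expansions in Theorem 1, and $a\in w+\mathfrak b$, $b\in2t^3+\mathfrak b$, such that
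$$W_h-a\lambda^h+b\mu^h\in t^{4h}\mathfrak a\quad(h\ge1),\qquad W_0-a+b\in\mathfrak b.$$

*Proof.* **Step 1: layers.** Let $h\ge1$. For $A\subset\Lambda$, let $p(A)$ be half its edge perimeter. Call $A$ *thin* if it is a site ($p=2$) or a domino ($p=3$). Every other nonempty set has $p\ge4$.

In each column, the number of horizontal faces exceeds its minimum by twice the number of pluses lying directly below a minus. So consecutive layers with plus sets $A$ (below) and $B$ (above) interact through $M(A,B)=t^{|A\setminus B|}$.

Give each layer its own variable $y_j$, and put
$$Z(\alpha,\psi)=\sum_{A_1,\dots,A_h\subset\Lambda}\alpha(A_1)\prod_{j=1}^hy_j^{p(A_j)}\prod_{j<h}M(A_j,A_{j+1})\ \psi(A_h).$$
We use four boundary vectors, each normalized to equal 1 at $\emptyset$:

- $\alpha^w(A)=e^{u|A|}$ is the wall.
- $\alpha^*$ is the sum over the layers $\le0$ when there is no wall.
- $\psi^\pm$ are the sums over the layers $>h$, with plus or minus boundary conditions.

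The last three converge $t$-adically as $N\to\infty$. Indeed, a term that depends on the far end of the box must have vertical faces in every intermediate layer. At $y_1=\dots=y_h=t$,
$$\mathcal W_h(\Lambda)=\log\frac{Z(\alpha^w,\psi^+)\,Z(\alpha^*,\psi^-)}{Z(\alpha^w,\psi^-)\,Z(\alpha^*,\psi^+)}.\tag{9}$$

Counting sites and dominoes in layer 0 gives
$$\alpha^*(A)=1+|A|(t^2-t^3)+t^3\,\#\{\text{dominoes in }A\}+O(t^4).$$
Hence $\alpha^w\equiv\alpha^*$ modulo $\mathfrak a$. Modulo $\mathfrak b$, the difference $\alpha^w-\alpha^*$ equals $w$ on a site and $2w-t^3$ on a domino. Also $\psi^+(A)-\psi^-(A)\equiv1$ modulo $t$ for $A\ne\emptyset$.

**Step 2: cut layers.** Let $L^\alpha_j(A)$ and $R^\psi_j(A)$ be the sums over the layers below and above $j$, given $A_j=A$. Normalize both to equal 1 at $\emptyset$. Then
$$\log Z(\alpha,\psi)=c(\alpha)+c'(\psi)+\sum_{A\text{ thin}}y_j^{p(A)}L_j^\alpha(A)R_j^\psi(A)+O(y_j^4),\tag{10}$$
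where $c$ and $c'$ do not involve $y_j$. These two terms cancel in (9). So every monomial of (9) has degree at least 2 in every $y_j$.

Call $j$ a *cut layer* of a monomial if its degree in $y_j$ is 2 or 3. By (10), the monomials with a cut at $j$ sum to
$$\sum_{A\text{ thin}}(L_j^w-L_j^*)(A)\ y_j^{p(A)}\ (R_j^+-R_j^-)(A).\tag{11}$$

For $k>j$, let $Y(A,B)$ be the sum over the layers strictly between $j$ and $k$, given $A_j=A$ and $A_k=B$. Then
$$R_j^\psi(A)=\frac{\sum_BY(A,B)\,y_k^{p(B)}R_k^\psi(B)}{\sum_BY(\emptyset,B)\,y_k^{p(B)}R_k^\psi(B)}.$$
Its part of degree 2 or 3 in $y_k$ is exactly
$$\sum_{B\text{ thin}}\left[\frac{Y(A,B)}{Y(\emptyset,\emptyset)}-\frac{Y(A,\emptyset)Y(\emptyset,B)}{Y(\emptyset,\emptyset)^2}\right]y_k^{p(B)}R_k^\psi(B).\tag{12}$$
The bracket does not depend on $\psi$.

Now sort the monomials of (9) by their set of cut layers. Apply (11) at the lowest cut and (12) at each later cut. This factors the sum into a piece next to the wall, a sequence of increments, and a piece next to the interface.

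Let $L_n(A)$, $T_n(A,B)$ and $R_n(A)$ denote these three kinds of pieces when they contain $n$ uncut layers. They come respectively from $L^w-L^*$, the bracket in (12), and $R^+-R^-$. In each we keep the terms of degree at least 4 in all $n$ layer variables, and then set those variables to $t$. Thus
$$L_n\in t^{4n}\mathfrak a,\qquad T_n,R_n\in t^{4n}\mathbb R[[t]].$$
The monomials with no cut contribute an element of $t^{4h}\mathfrak a$.

For $n\ge1$, $T_n$ is in fact divisible by $t^{4n+1}$. To see this, set $t=0$ while keeping the $y_i$. The sets $A_i$ must then increase up to the thin set $B$, so no $y_i$ appears with degree 4 or more.

**Step 3: infinite volume.** The functions $L_j^\alpha(A)$ and $R_j^\psi(A)$ are normalized expectations of local observables supported on $A$. The bracket in (12) is a covariance of local observables supported on $A$ and $B$. These observables lower the degree in $t$ by at most 2.

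Expand in column polymers, modulo any fixed power of $t$. The pieces do not depend on $\Lambda$ when $A$ is far from its boundary, and $T_n(A,B)$ vanishes when $B$ is far from $A$. We may therefore divide by $|\Lambda|$ and pass to the limit.

By lattice symmetry, only the type of $A$ matters: site or domino. Thus $R_n$ becomes a column vector with two entries. Summing over $B$ of each type makes $T_n$ a $2\times2$ matrix. Finally $L_n$ becomes a row vector, whose domino entry is doubled because there are two dominoes per site.

Since $T_0(A,B)=t^{|A\setminus B|}-t^{|A|}$, we have
$$T_0=\begin{pmatrix}1-t&4(1-t)\\2(t-t^2)&1+6t-7t^2\end{pmatrix}.$$
Step 1 gives $L_0\equiv(w,\ 4w-2t^3)$ modulo $\mathfrak b$, and $R_0\equiv(1,1)^{\mathsf T}$ modulo $t$.

Put $D=\mathrm{diag}(t^2,t^3)$ and $T(z)=\sum T_nz^n$, and define $L(z)$ and $R(z)$ likewise. We have shown that
$$\sum_{h\ge1}(W_h-E_h)z^h=L(z)\,(1-zDT(z))^{-1}\,zD\,R(z),\qquad E_h\in t^{4h}\mathfrak a.\tag{13}$$

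**Step 4: the two poles.** Let
$$\mathcal D(z)=\det(1-zDT(z))=1-z\big(t^2T_{11}(z)+t^3T_{22}(z)\big)+z^2t^5\det T(z).$$
Substitute $z=1/(t^2x)$ or $z=1/(t^3x)$, with $x$ a unit. In both cases $T(z)\equiv T_0$ modulo $t^2$. After clearing denominators, the equation $\mathcal D=0$ reads, modulo $t^2$,
$$x^2-x+t=0\qquad\text{or}\qquad tx^2-x+1-3t=0.$$
Each has the simple root $x=1$ at $t=0$. Hensel's lemma gives exact roots $x=1-t+\cdots$ and $x=1-2t+\cdots$. These define $\lambda$ and $\mu$, with $\mathcal D(1/\lambda)=\mathcal D(1/\mu)=0$.

Whenever $G(1/\kappa)$ converges $t$-adically, a series $G=\sum G_kz^k$ satisfies
$$[z^n]\frac{G(z)}{1-\kappa z}=G(1/\kappa)\kappa^n-\sum_{k>n}G_k\kappa^{n-k}.\tag{14}$$
For $k\ge2$, the coefficient of $z^k$ in $\mathcal D$ is divisible by $t^{4k-3}$. Applying (14) twice gives $\mathcal D=(1-\lambda z)(1-\mu z)U$, with $U_0=1$ and $U_n$ divisible by $t^{4n}$.

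The right side of (13) is therefore
$$\frac{G(z)}{1-\lambda z}-\frac{G(z)}{1-\mu z},\qquad G=\frac{L\,(D-zt^5\operatorname{adj}T)\,R}{(\lambda-\mu)\,U}.$$
Here $G_0\in\mathfrak a$, and $G_k\in t^{4k-1}\mathfrak a$ for $k\ge1$. By (14), the proposition holds for $h\ge1$ with $a=G(1/\lambda)$ and $b=G(1/\mu)$. Modulo $\mathfrak b$,
$$a\equiv w,\qquad b\equiv w-(w,\ 4w-2t^3)\begin{pmatrix}1&-4\\0&1\end{pmatrix}\binom11=2t^3.$$

**Step 5: level 0.** Up to order $t^3$, only site spikes, domino spikes and one-site bubbles contribute. Per column, $\log Z_0$ and $\log Z_*$ equal respectively
$$u+t^2e^{-u}+2t^3e^{-2u}-t^3e^u+O(t^4)\qquad\text{and}\qquad2t^2+4t^3-2t^3+O(t^4).$$
Hence $W_0\equiv u-t^2-t^3\equiv a-b$ modulo $\mathfrak b$. ∎

## 5. Convergence

We have not estimated the size of the pieces next to the interface, which are the analogue of the base in [GL]. The next lemma makes this unnecessary.

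**Lemma 6.** Let $\Theta\in1+t\mathbb R[[t]]$ and $0\ne A\in\mathcal R$. Suppose $|[t^iu^k]A\Theta^h|\le C^{h+k}$ whenever $i<h$. Then $\Theta$ and $A$ converge near the origin.

*Proof.* Choose $k$ with $A_k=[u^k]A\ne0$. Let $\zeta(z)$ be the formal solution of $\zeta=z\Theta(\zeta)$. The Lagrange–Bürmann formula states that
$$\sum_hz^h\,[t^h](H\Theta^h)=\frac{H(\zeta)}{1-z\Theta'(\zeta)}.$$
By hypothesis, the left side converges for $H=tA_k$ and for $H=t^2A_k$. The quotient of these two series is $\zeta$, so $\zeta$ converges. Hence so does its compositional inverse $t/\Theta(t)$.

Finally, write $A=(A\Theta^h)\Theta^{-h}$ with $h=i+1$. This gives an exponential bound on $[t^iu^k]A$. ∎

By (8) and Proposition 5, modulo $t^h$,
$$a(\lambda/t^2)^h\equiv t^{-2h}g_h,\qquad b(\mu/t^3)^h\equiv t^{-3h}(a\lambda^h-g_h).$$
Recall that $|g_h|\le4$ on a fixed polydisc. Cauchy's estimates and Lemma 6 show first that $a,\lambda$ converge, and then that $b,\mu$ converge.

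Thus $e_h=g_h-a\lambda^h+b\mu^h$ is bounded, uniformly in $h$, on a smaller polydisc. For $h\ge1$ it lies in $t^{4h}\mathfrak a$. So for small $t>0$ and $|u|\le t$,
$$|e_h|\le(Ct)^{4h}(|w|+t^3),\qquad|\partial_ue_h|\le(Ct)^{4h}.$$
Moreover $(Ct)^{4h}=O(t\mu^h)$. Since $e_0\in\mathfrak b$, the same bounds hold for $h=0$ with $O(t)$ in place of $(Ct)^{4h}$.

Define $u_w(t)$ by $a(t,u_w)=0$. Since $a\in w+\mathfrak b$, the implicit function theorem shows that $u_w$ is analytic and equals $t^2-t^3+O(t^4)$. Put $v=u-u_w$. We conclude that, uniformly in $h\ge0$ and $|u|\le t$,
$$g_h=v\lambda^h(1+O(t))-2t^3\mu^h(1+O(t)),\qquad\partial_ug_h=\lambda^h(1+O(t)).\tag{15}$$

## 6. Stable levels

From now on $t>0$ is small, $u\in[-t,t]$, $r=2t$ and $\varepsilon=r^{1/200}$. In particular $C\varepsilon\le\delta$, and all $\mathcal Z_h(V)$ are positive.

For a contour of exterior level $h$, put
$$Q(\Gamma)=\prod_{A\text{ interior}}\mathcal Z_{h(A)}(A^-)/\mathcal Z_h(A^-).$$
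Iterating (5) writes $\mathcal Z_h(V)$ as a polymer partition function. Its polymers are the contours of exterior level $h$, with weights $\rho Q$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals 1 on $(-\infty,0]$ and 0 on $[1,\infty)$. Let $f_h$ be the free energy of the truncated weights $\rho Q\,\chi(\log Q-17|S|)$. The bounds (1) apply to these weights.

The $u$-derivatives of $\log Z_j(\Lambda)$ are differences of cumulants of $N_1$. Hence $|\partial_u^k\log Q|\le C_k|S|^{2k}$. Cauchy's estimate gives $|\partial_u^k\rho|\le k!\,t^{-k}\bar\rho$. So the cluster series can be differentiated term by term, and $f_h$ is $C^\infty$ in $u$. Clusters of size at least $L$ contribute at most $t^{-1}(C\varepsilon)^L$ to $\partial_uf_h$.

Put
$$\bar f=\sup_hf_h,\qquad d_h=\bar f-f_h\in[0,C\varepsilon].$$
Call $h$ *stable* if $d_h=0$. Call a contour of exterior level $h$ *small* if it fits in a square of side at most $1/d_h$, and *large* otherwise. We include the Pirogov–Sinai induction because there are infinitely many levels.

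**Lemma 7.** (i) $\mathcal Z_h(V)\le\exp(\bar f|V|+|\partial V|)$ for every $h$ and every full $V$.

(ii) $Q(\Gamma)\le e^{17|S|}$ for every small contour. So small contours are not truncated.

*Proof.* We induct on the size of $V$ and of the hull, for all levels at once.

(ii) Every level-$h$ polymer inside a small contour is small. By induction and (1),
$$\mathcal Z_h(A^-)\ge\exp(f_h|A^-|-|\partial A^-|).$$
Bound the numerators of $Q$ by (i). We have $d_h\sum|A^-|\le|S|$ and $\sum|\partial A^-|\le8|S|$, so $Q\le e^{17|S|}$.

(i) If $d_h=0$, this follows from (ii) and (1). Otherwise, fix the outermost large contours in (5). The region outside them carries the gas of small contours. Its free energy is at most $f_h+(C\varepsilon)^{1/d_h}\le\bar f-d_h/2$. Apply (1) to that region and the induction hypothesis to the interiors:
$$\mathcal Z_h(V)\le e^{\bar f|V|+C\varepsilon|\partial V|}\sum_{\text{large outermost families}}e^{-\frac{d_h}2|V\setminus\bigcup\text{hulls}|}\prod|\rho|\,e^{C_1|S|}.$$

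Consider the auxiliary gas of large contours with weights $|\rho|e^{(C_1+1)|S|}$. Let $\hat Z$ be its partition function and $\hat f$ its free energy. Then $0\le\hat f\le(C\varepsilon)^{1/d_h}\le d_h/2$. By (1),
$$e^{\hat f|\text{hull}|}\le e^{|S|}\prod_A\hat Z(A^-).$$
The sum above is therefore at most $e^{-\hat f|V|}\hat Z(V)\le e^{C\varepsilon|\partial V|}$. ∎

**Lemma 8.** Suppose $d_h(n+2)\le1$. Then $\log Z_h(\Lambda_n)=\bar fn^2+O(n)$. Under $P^h_{\Lambda_n}$, each column is flat at level $h$ with probability at least $1-C\varepsilon$. Each spin agrees with $\eta^h$ with probability at least $1-C\varepsilon$.

*Proof.* No contour in $\Lambda_n^+$ is truncated, so (1) gives the first claim.

Insert in (4) the indicator that column $x$ is not flat at level $h$. Every nonzero term of (5) then has an outermost contour $\Gamma$ whose hull contains $x$. If $x$ lies in some $A^-$, positivity of (4) shows that the sum inside $A^-$ is between $0$ and $\mathcal Z_{h(A)}(A^-)$. Otherwise $\Gamma$ determines the indicator. The remaining ratio of polymer partition functions is at most $e^{|S|}$. So the probability is at most
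$$\sum_{\Gamma:\ x\in\text{hull}}|\rho|\,Q\,e^{|S|}\le C\varepsilon.$$
Given $I$, the Peierls bound shows that a site is enclosed by a bubble with probability at most $\varepsilon$. ∎

**Lemma 9.** For every $h\ge0$,
$$|\bar f-f_*-d_h-g_h|\le t^{4h+4}+t\,d_h.\tag{16}$$
If $h$ is stable at $u$, then $\partial_uf_h(u)=\lambda^h(1+O(t))$.

*Proof.* Let $L=\min(\ell_h,\lfloor1/d_h\rfloor-2)$. No level-$h$ contour in $\Lambda_L^+$ is truncated. By (1),
$$|f_h-f_*-\Delta_L\mathcal W_h|\le(C\varepsilon)^L.$$
By Lemma 4, (8) and the Schwarz lemma, $|\Delta_L\mathcal W_h-g_h|\le8(t/r_0)^L$.

These two errors total at most $t^{L/300}$. This is at most $t^{4h+4}$ if $L=\ell_h$. Otherwise it is at most $t\,d_h$, because $d_h\le C\varepsilon$. This proves (16).

If $d_h=0$, the truncated and true weights also have equal first derivatives at $u$. Hence $|\partial_uf_h-\partial_ug_h|\le t^{-1}(C\varepsilon)^{\ell_h}\le t^{4h+4}$. Now use (15). ∎

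## 7. Proof of Theorem 1

Put $G=\bar f-f_*$. By (16),
$$G\ge g_h-t^{4h+4}\ \text{ for all }h,\qquad G\le g_h+t^{4h+4}\ \text{ for stable }h.\tag{17}$$
Letting $h\to\infty$ gives $G\ge0$. If $G>0$, then (16) bounds $d_h$ away from zero for large $h$. In that case a stable level exists.

**The wetting point.** Let $v\le0$. By (15), $g_h+t^{4h+4}<0$ for all $h$, so no level is stable. Hence $G=0$, and (16) gives
$$d_h\asymp\lambda^h\quad(u<u_w),\qquad d_h\asymp\mu^h\quad(u=u_w).\tag{18}$$
If $v>0$, then $g_h>t^{4h+4}$ for large $h$, so $G>0$.

In either case, some $h\le C_t\log n$ satisfies $d_h(n+2)\le1$. Changing the boundary condition from $\eta^h$ to $\eta^0$ affects $4nh$ bonds. Lemma 8 therefore gives
$$Z_0(\Lambda_n)\ge\exp(\bar fn^2-C_tn\log n).\tag{19}$$
With Lemma 7(i), this proves $F=G$.

**The layering points.** On a compact subset of $(u_w,t]$, $F$ is bounded below by a positive constant. There it is the maximum of finitely many smooth functions $f_h-f_*$.

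If $h<j$ are both stable at $u$, Lemma 9 gives $\partial_uf_h>\partial_uf_j$. So just to the right of any $u$, only the smallest level stable at $u$ remains stable. Just to the left, only the largest does. The stable level is thus a nonincreasing step function of $u$, and it is unique except at its jumps.

Every level occurs. Take $v=2t^{5/2}(\mu/\lambda)^h$. Then (15) gives:

- $g_h-t^{4h+4}=v\lambda^h(1+O(\sqrt t))$;
- $g_j+t^{4j+4}\le2v\lambda^{h+1}$ for $j>h$;
- $g_j+t^{4j+4}<0$ for $j<h$.

By (17), only $h$ is stable at this point.

We obtain points $u_0>u_1>\cdots$ such that $h$ is stable exactly on $[u_h,u_{h-1}]$. On that interval $F=f_h-f_*$, and Lemma 9 gives the formula for $F'$.

At $u_h$ we have $|g_h-g_{h+1}|\le2t^{4h+4}$. By (15), this forces $v\lambda^h=2t^3\mu^h(1+O(t))$. This proves (b).

On $(u_h,u_{h-1})$ we have $v\asymp(\mu/\lambda)^h$, so $F'\asymp\lambda^h\asymp v^{\nu-1}$. Since $F$ is continuous at $u_w$ by (17), integration proves (d).

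**Gibbs states.** Let $h$ be stable. Average $P^h_{\Lambda_n}$ over the horizontal translations that bring a site of $\Lambda_n$ to the origin, and take a limit point $P^{(h)}$. This is a translation-invariant Gibbs state. It has thickness $h$ by Lemma 8. At $u_h$ this gives the two states in (c).

For fixed $j$, consider the functions
$$n^{-2}\Big(\log Z_j(\Lambda_n)+\int_0^uE^-_{\Lambda_n,u'}[N_1]\,du'\Big).$$
They are convex in $u$, with derivative $n^{-2}E^j_{\Lambda_n}[N_1]$. Their limit does not depend on $j$. By the bubble expansion, $n^{-2}E^-_{\Lambda_n}[N_1]$ converges uniformly to $P^-(\sigma_z=+)$, for $z$ in layer 1. So wherever $F$ is differentiable,
$$\lim_n n^{-2}E^j_{\Lambda_n}[N_1]=F'(u)+P^-(\sigma_z=+).\tag{20}$$
For $j=0$, the left side is $P^+(\sigma_z=+)$.

Two stochastically ordered Gibbs states with the same marginal at one site are equal. To see this, couple them monotonically. The conditional mean of a spin is strictly increasing in each neighbour. So almost sure agreement at one site spreads to its neighbours, and then to every site.

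For $u\le u_w$ we have $F'(u)=0$, using (d) at $u_w$. Then (20) gives $P^+=P^-$. For $u\in(u_h,u_{h-1})$, (20) with $j=0$ and $j=h$ gives $P^+=P^{(h)}$. This completes (a) and (c). ∎

## 8. Proof of Theorem 2

For a set $\mathcal J$ of levels, let $N_{\mathcal J}$ count the columns of $\Lambda_n$ that are not flat at a level in $\mathcal J$. Tilt the interface by $e^{sN_{\mathcal J}}$. This adds $s$ times an indicator to $\varphi_{\{x\}^+}$, and (3) still holds for $|s|\le r$.

Lemma 7 and the interface statements of Lemma 8 therefore hold in the tilted model, for $0\le s\le t$. We mark tilted quantities with a superscript $s$. We claim that
$$|\partial_sf_j^s|\le1/t\ \text{ for all }j,\qquad|\partial_sf_j^s|\le C\varepsilon\ \text{ for }j\in\mathcal J.\tag{21}$$

The first bound follows as for $\partial_u$, from $|\partial_s\rho|\le\bar\rho/t$ and $|\partial_s\log Q|\le|S|^2$. For the second, take a contour of exterior level $j\in\mathcal J$. If $m=0$, then $\rho$ does not depend on $s$. Otherwise $m\ge4$, so $\bar\rho/t\le2\bar\rho\,r^{-m/4}$ and (6) applies.

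**Lower bound.** Take $s=(\log n)^2/n$. Let $H$ be the largest integer such that $d_j\ge s/t$ for all $j\le H$. By (18), $H\ge h_n-C_t\log\log n$.

Take $\mathcal J=\{j:j>H\}$. By (21), $\bar f^s\le\bar f+C\varepsilon s$. Lemma 7(i) and (19) give
$$E^0_{\Lambda_n}e^{sN_{\mathcal J}}=Z_0^s(\Lambda_n)/Z_0(\Lambda_n)\le\exp(C\varepsilon sn^2+C_tn\log n).$$
Since $sn^2=n(\log n)^2$, Markov's inequality gives $N_{\mathcal J}\le2C\varepsilon n^2$ with probability tending to 1.

**Upper bound.** Let $k$ be the least level with $d_k\le1/(4n)$. By (18), $k\le h_n+C_t$. Take $\mathcal J=\{k\}$.

For $0\le s\le t/(8n)$, (21) gives $d^s_k\le1/(2n)$. Lemma 8 in the tilted model then gives $\partial_s\log Z_k^s(\Lambda_n)\le C\varepsilon n^2$. Integrate up to $s=t/(8n)$ and apply Markov's inequality. This shows that $N_{\mathcal J}\le2C\varepsilon n^2$ with $P^k_{\Lambda_n}$-probability tending to 1.

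Given any interface, the bubbles are dominated by an independent family in which each bubble has probability equal to its weight. For that family, the number of enclosed sites in layer $k+1$, counted with multiplicity, has mean at most $\varepsilon n^2$ and variance $O(n^2)$. So, with probability tending to 1, $\sigma$ and $I$ differ at no more than $2\varepsilon n^2$ sites of that layer.

Under $P^k_{\Lambda_n}$, layer $k+1$ thus contains at most $C\varepsilon n^2$ minuses, with probability tending to 1. This is an increasing event. The same therefore holds under $P^0_{\Lambda_n}$, and in the cube with a plus top.

Applying the bubble bound once more, at most $C\varepsilon n^2$ columns are flat at a level above $k$. Since $C\varepsilon\le\delta$, this and the lower bound prove the theorem. ∎

## References

[ADM1] K. S. Alexander, F. Dunlop, S. Miracle-Solé, *Layering in the Ising model*, J. Stat. Phys. 141 (2010); arXiv:0911.2105.

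[ADM2] K. S. Alexander, F. Dunlop, S. Miracle-Solé, *Layering and wetting transitions for an SOS interface*, J. Stat. Phys. 142 (2011); arXiv:0908.0321.

[Ba] A. G. Basuev, *Ising model in half-space: a series of phase transitions in low magnetic fields*, Theor. Math. Phys. 153 (2007).

[BF] J. Bricmont, J. Fröhlich, *Statistical mechanical methods in particle structure analysis of lattice field theories II*, Comm. Math. Phys. 98 (1985).

[BI] C. Borgs, J. Z. Imbrie, *A unified approach to phase diagrams in field theory and statistical mechanics*, Comm. Math. Phys. 123 (1989).

[CGL] J. Chen, R. Gheissari, E. Lubetzky, *Logarithmic delocalization of low temperature 3D Ising and Potts interfaces above a hard floor*, arXiv:2409.06079.

[D] R. L. Dobrushin, *Gibbs state describing coexistence of phases for a three-dimensional Ising model*, Theory Probab. Appl. 17 (1972).

[FP] J. Fröhlich, C.-E. Pfister, *Semi-infinite Ising model I, II*, Comm. Math. Phys. 109 and 112 (1987).

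[FV] S. Friedli, Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.

[GL] R. Gheissari, E. Lubetzky, *Maximum and shape of interfaces in 3D Ising crystals*, arXiv:1901.04980.

[HKZ] P. Holický, R. Kotecký, M. Zahradník, *Rigid interfaces for lattice models at low temperatures*, J. Stat. Phys. 50 (1988).

[IV] D. Ioffe, Y. Velenik, *Low-temperature interfaces: prewetting, layering, faceting and Ferrari–Spohn diffusions*, arXiv:1611.00658.

[KP] R. Kotecký, D. Preiss, *Cluster expansion for abstract polymer models*, Comm. Math. Phys. 103 (1986).

[L1] H. Lacoin, *Wetting and layering for Solid-on-Solid I*, arXiv:1703.06162.

[L2] H. Lacoin, *Wetting and layering for Solid-on-Solid II*, arXiv:1712.03736.

[PSW] R. Pandit, M. Schick, M. Wortis, *Systematics of multilayer adsorption phenomena on attractive substrates*, Phys. Rev. B 26 (1982).

[Sc] R. S. Schor, *The particle structure of ν-dimensional Ising models at low temperatures*, Comm. Math. Phys. 59 (1978).

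[Z] M. Zahradník, *An alternate version of Pirogov–Sinai theory*, Comm. Math. Phys. 93 (1984).
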